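\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\ew}{ew}
\DeclareMathOperator{\fw}{fw}
\DeclareMathOperator{\crs}{cr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\chil}{\chi_{\mathrm{loc}}}
\newcommand{\emphdef}[1]{\textbf{\emph{#1}}}

\title{Logarithmic Edge-Width Thresholds for Colorings\\
  and Splitting Cycles of Graphs on Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  How long must the non-contractible cycles of an embedded graph be before
  it can be colored almost like a planar graph?  Hutchinson proved in 1995
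  that a graph with even faces on an orientable surface of genus~$g$ is
  3-colorable if its edge-width is exponentially large in~$g$.  The bound
  was later made polynomial.  We show that the correct order is $\log g$.

  Our starting point is the passage between Riemannian and discrete systolic
  geometry by means of nets.  We carry it out at a coarse scale: For every
  cellular graph of edge-width~$w$, we find another cellular graph on the
  same surface in which the length of every homotopy class is divided by
  $\Omega(w/\log g)$.

  This also yields the optimal error term in the coloring-flow duality of
  DeVos, Goddyn, Mohar, Vertigan, and Zhu, and the optimal threshold
  $\Theta(\log g)$ in the theorem of Hutchinson, Richter, and Seymour on
  4-coloring Eulerian triangulations.

  Finally, we prove that face-width $O(\log g)$ guarantees, for every~$h$,
  a cycle splitting the surface into parts of genus $h$ and $g-h$.
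  Triangulations of arithmetic surfaces show that this order is again
  optimal.
\end{abstract}

\section{Introduction}

A graph on a surface is often called \emph{locally planar} if its
\emph{edge-width}, the minimum length of a non-contractible cycle, is large.
Many theorems on planar graphs remain true for such graphs up to a small
loss that is independent of the surface; see the book by Mohar and
Thomassen~\cite{MT}.  For instance, locally planar graphs are
5-colorable~\cite{Th}.  On orientable surfaces, they are 3-colorable if all
faces have even length~\cite{Hu}, and 4-colorable if they are triangulations
with even degrees~\cite{HRS}.  The original proofs cut the surface along
disjoint cycles, or find a prescribed minor in the graph, and the edge-width
that they require grows quickly with the genus~$g$.

This article is about the edge-width that is really needed.  Graphs with
large girth and large chromatic number show that it is at least logarithmic
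in~$g$.  Fisk and Mohar~\cite{FM} reached a logarithmic bound at the price
of one more color, and Postle and Thomas~\cite{PT} reached it for the five
color theorem, among many other results.  These arguments are local and do
not distinguish between orientable and non-orientable surfaces.  They
therefore cannot give Hutchinson's three color theorem, which fails on the
projective plane~\cite{Yo}.  We determine the order of the threshold in that
theorem, and in three other statements of a similarly global nature.

Our approach comes from the article of Colin de Verdi\`ere, Hubard, and de
Mesmay~\cite{CHM}.  They regard an embedded graph and a Riemannian metric as
two ways of assigning lengths to homotopy classes, and they move systolic
inequalities from one to the other by replacing the metric with the Delaunay
triangulation of a net.  Their nets are very fine.  We apply the same idea
with cells that are as large as possible, so that the given graph plays the
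role of the continuous surface.  Gromov's inequality~\cite{Gr} suggests the
scale: A surface of genus~$g$ and systole~$w$ has area
$\Omega(g\,(w/\log g)^2)$, which leaves room for about $g$ cells of size
$w/\log g$.

Throughout, surfaces are \emph{orientable}, have \emph{no boundary}, and
have genus $g\ge2$.  We make no effort to optimize the constants, so our
bounds improve on the earlier ones only when $g$ is large.

Section~\ref{S:prelim} contains the background.  The geometric result is
proved in Section~\ref{S:coarse}; Sections \ref{S:color} and~\ref{S:split}
apply it, and can be read in either order.  We now describe their contents
and the related work.

\paragraph*{Coarse graphs.}
In Section~\ref{S:coarse}, given a cellular graph~$G$ of edge-width~$w$, we
build a cellular graph~$Y$ such that every closed walk of length~$\ell$
in~$G$ is homotopic to a closed walk of length $O(\ell\log g/w)$ in~$Y$.
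All applications follow one pattern.  We first solve a topological problem
on~$Y$, paying a constant on each edge.  Seen from~$G$, this solution costs
only $O(\log g/w)$ per edge, which is small enough to be absorbed.

The Voronoi diagram of a coarse net does not suffice to build~$Y$, because a
short path may cross many of its cells.  We use instead balls with random
exponential radii, as in Bartal~\cite{Ba}.  The way we count the balls along
a path is borrowed from the work of Kamma, Krauthgamer, and
Nguyen~\cite{KKN}, Cheung~\cite{Ch}, and Filtser~\cite{Fi} on Steiner point
removal; the shortcut partitions of Chang et al.~\cite{CC} are also closely
related.  This loses a factor logarithmic in the number of vertices.  To
make it logarithmic in the genus, we first replace $G$ with a weighted graph
with $O(g^4)$ vertices.  That step uses an exchange argument on a shortest
cut graph, in the spirit of Erickson and Har-Peled~\cite{EH}.

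\paragraph*{Colorings.}
Hutchinson~\cite{Hu} proved that a graph with even faces is 3-colorable if
its edge-width is at least $2^{3g+5}$.  The best bound that we are aware of
is due to Bang, Dvo\v{r}\'ak, Heath, and Lidick\'y~\cite{BDHL}, and is
polynomial in~$g$.  It relies on the flatness theorem of integer programming
in dimension~$2g$, whose constant is at least linear in the dimension.  In
Section~\ref{S:color}, we prove that the threshold is $\Theta(\log g)$.
More generally, the edge-width that forces a homomorphism to the cycle of
length $2k+1$ is $\Theta(k\log g)$.

We deduce this from a quantitative form of coloring-flow duality.  DeVos,
Goddyn, Mohar, Vertigan, and Zhu~\cite{DGMVZ} showed that, on a fixed
surface, the circular chromatic number of a graph approaches the circular
flow number of its dual as the edge-width~$w$ grows.  We show that their
inverses differ by $O(\log g/w)$, which is optimal.  As in their proof, we
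correct the periods of a local tension by a small perturbation; the
contribution here is the size of this perturbation.

We also prove that the threshold is $\Theta(\log g)$ in the theorem of
Hutchinson, Richter, and Seymour~\cite{HRS} on Eulerian triangulations.  In
this case the obstruction is not abelian, and real-valued functions are
replaced with maps to a tree.  To our knowledge, no sublinear bound was
available for any of these statements.

\paragraph*{Splitting cycles.}
A cycle is \emph{splitting} if it separates the surface into two parts of
positive genus; its \emph{type} is the smaller of the two genera.  Zha and
Zhao~\cite{ZZ} proved that face-width six ensures that some splitting cycle
exists.  By a theorem of Robertson and Seymour~\cite{RS}, all types occur if
the face-width is large enough in terms of~$g$.  Mohar and
Thomassen~\cite{MT} conjectured that all types occur in every triangulation,
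and Despr\'e and Lazarus~\cite{DL} found counterexamples, which are
embeddings of complete graphs and thus have face-width three.

In Section~\ref{S:split}, we show that face-width $O(\log g)$ ensures that
all types occur.  Conversely, for infinitely many~$g$, we give
triangulations of face-width $\Omega(\log g)$ in which all splitting cycles
are very unbalanced.  In particular, no constant lower bound on the
face-width repairs the conjecture.  The examples are obtained as
in~\cite[Section~3.2]{CHM}, from the surfaces of Buser and Sarnak, but with
a coarse net.

\section{Preliminaries}\label{S:prelim}

\subsection{Graphs and Curves on Surfaces}

We use the standard notions of~\cite{MT}.  In the whole article, $S$ is a
closed connected orientable surface of genus $g\ge2$, and logarithms are
natural.  Graphs may have loops and multiple edges, except that the graphs
to be colored have no loops.  An embedded graph is \emphdef{cellular} if its
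faces are open disks, and is a \emphdef{cut graph} if moreover it has a
single face.  Every cellular graph contains a cut graph.  Triangulations and
quadrangulations are simple graphs, and a triangulation is
\emphdef{Eulerian} if all its degrees are even.

Edges have length one, except in a \emphdef{weighted} graph, where they have
arbitrary non-negative lengths.  The length of a walk~$W$ is~$|W|$.  For a
cellular graph~$G$ and a closed curve~$\gamma$, we write $\|\gamma\|_G$ for
the minimum length of a closed walk in~$G$ freely homotopic to~$\gamma$.
The \emphdef{edge-width} $\ew(G)$ is the minimum of $\|\gamma\|_G$ over all
non-contractible~$\gamma$.

We write $\crs(G,\gamma)$ for the number of times $\gamma$ meets~$G$.  The
\emphdef{face-width} $\fw(G)$ is the minimum of $\crs(G,\gamma)$ over all
non-contractible~$\gamma$; for triangulations, it equals the edge-width.
The \emphdef{radial graph}~$R$ of~$G$ has the vertices of~$G$ and one new
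vertex in each face, joined to each corner of that face; the edges of~$G$
are not kept.  It is cellular, and satisfies
\begin{equation}\label{E:radial}
  \ew(R)=2\fw(G),\qquad \|\gamma\|_R\le2\crs(G,\gamma).
\end{equation}
Finally, $i(\sigma,\gamma)$ is the minimum number of intersections of two
closed curves homotopic to $\sigma$ and~$\gamma$.  We will need the
following theorem, stated here for a single curve.

\begin{theorem}[Schrijver~\cite{Sch}]\label{T:schrijver}
  Let $G$ be a graph embedded on~$S$, and let $\sigma$ be a
  non-contractible simple closed curve.  Then $G$ has a cycle, without
  repeated vertices, that is homotopic to~$\sigma$ if and only if:
  \begin{enumerate}
  \item $\crs(G,\gamma)\ge i(\sigma,\gamma)$ for every closed
    curve~$\gamma$;
  \item this inequality is strict whenever $\gamma$ is the concatenation of
    two closed curves $\gamma_1$ and~$\gamma_2$, based at a point
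    outside~$G$, with $\crs(G,\gamma_j)\not\equiv i(\sigma,\gamma_j)\pmod2$
    for $j=1,2$.
  \end{enumerate}
\end{theorem}

\subsection{Cocycles and Circular Colorings}

A \emphdef{cocycle} on a cellular graph, also called a local tension,
assigns an element of an abelian group to each directed edge, so that
reversing an edge changes the sign and the sum around each face is zero.
Summing along closed walks gives a homomorphism defined on $\pi_1(S)$, whose
values are the \emphdef{periods} of the cocycle.  Every homomorphism from
$\pi_1(S)$ to the group arises in this way.  The next lemma is the dual form
of a classical fact on flows, due to Tutte~\cite{Tu}.

\begin{lemma}\label{L:lift}
  Let $q>0$.  On a cellular graph of a closed orientable surface, every
  cocycle with values in $\R/q\Z$ is the reduction of a real cocycle with
  values in $[-q,q]$.
\end{lemma}
\begin{proof}
  Direct the edges, and let $x$ be the vector of representatives in $[0,q)$
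  of their values.  Orient the faces coherently.  The sums around the faces
  form a vector~$Ax$, where $A$ is the incidence matrix of an orientation
  of the dual graph, and $Ax/q$ is integral.  Since $A$ is totally
  unimodular, the non-empty polytope $\{y\mid 0\le y\le1,\ Ay=Ax/q\}$
  contains an integral point~$y$.  We take $x-qy$.
\end{proof}

The \emphdef{circular chromatic number} $\chi_c(G)$ is the smallest~$q$ for
which the vertices can be mapped to the circle $\R/q\Z$ with adjacent
vertices at distance at least one.  It is at most $2+1/k$ if and only if $G$
has a homomorphism to the cycle of length $2k+1$; for $k=1$, this means that
$G$ is 3-colorable (see Zhu~\cite{Zh}).  Following~\cite{DGMVZ}, $\chil(G)$
is the smallest~$q$ such that some real cocycle~$\varphi$ satisfies
$1\le|\varphi(e)|\le q-1$ on all edges.  It is the circular flow number of
the dual graph, and $\chil(G)\le\chi_c(G)$.

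\subsection{Hyperbolic Surfaces}

Hyperbolic geometry appears only in Section~\ref{S:split-lower}.  The
\emphdef{systole} of a closed hyperbolic surface is the minimum length of a
non-contractible closed curve.  Its \emphdef{Cheeger constant} is the
infimum, over all families of curves cutting it into two parts, of their
total length divided by the smaller of the two areas.

\begin{theorem}[\cite{BS,Vi,Bu}]\label{T:arith}
  There are constants $c_1,c_2>0$ such that, for infinitely many~$g$, some
  hyperbolic surface of genus~$g$ has systole at least $c_1\log g$ and
  Cheeger constant at least~$c_2$.
\end{theorem}
The surfaces are the principal congruence covers of a compact arithmetic
surface, and the bound on the systole is due to Buser and Sarnak~\cite{BS}.
Their first eigenvalue is at least $3/16$, by Selberg's theorem and the
Jacquet--Langlands correspondence (see Vign\'eras~\cite{Vi}).  Buser's
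inequality~\cite{Bu} then bounds the Cheeger constant from below.

\section{From Fine to Coarse Graphs}\label{S:coarse}

We fix the constant $C=2\cdot10^5$ for the rest of the article.  The
following theorem is the source of all our upper bounds.

\begin{theorem}\label{T:coarse}
  Let $G$ be a cellular graph on~$S$.  There is a cellular graph~$Y$
  on~$S$, with a single vertex, such that every closed curve~$\gamma$
  satisfies
  \[\|\gamma\|_Y\le\frac{C\log g}{\ew(G)}\,\|\gamma\|_G.\]
\end{theorem}

Note that both $G$ and~$Y$ are unweighted.  We go from one to the other
through a weighted graph, using two propositions.

\begin{proposition}\label{P:small}
  Let $G$ be a cellular graph on~$S$.  There is a weighted cellular
  graph~$H$ on~$S$, with at most $(24g)^4$ vertices, such that
  $\ew(H)\ge\ew(G)$ and $\|\gamma\|_H\le13\|\gamma\|_G$ for every closed
  curve~$\gamma$.
\end{proposition}

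\begin{proposition}\label{P:carve}
  Let $n\ge2$ and $w>0$.  Let $H$ be a weighted cellular graph on~$S$ with
  at most $n$ vertices and with $\ew(H)\ge w$.  There is an unweighted
  cellular graph~$Y$ on~$S$, with a single vertex, such that
  $\|\gamma\|_Y\le\frac{630\log n}{w}\|\gamma\|_H$ for every closed
  curve~$\gamma$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{T:coarse}]
  We apply Proposition~\ref{P:small}, and then Proposition~\ref{P:carve}
  with $n=(24g)^4$ and $w=\ew(G)$.  Since $g\ge2$, we have
  $\log n\le23\log g$, and $13\cdot630\cdot23\le C$.
\end{proof}

\subsection{Bounding the Number of Vertices}

Let $w=\ew(G)$, and let $\Gamma$ be a cut graph contained in~$G$ with as few
edges as possible.  It has no vertex of degree one.  Its vertices of degree
at least three divide it into paths, possibly closed, which we call
\emph{branches}.  By Euler's formula, there are at most $6g-3$ branches.

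Cutting $S$ along~$\Gamma$ gives a closed disk~$D$, on which $G$ becomes a
plane graph~$\hat G$.  The boundary of~$D$ consists of at most $12g-6$
\emph{sides}, two for each branch, separated by \emph{corners}.  A
\emph{chord} is a path of~$\hat G$ that joins two distinct vertices
of~$\partial D$ and otherwise lies in the interior of~$D$.  The minimality
of~$\Gamma$ restricts the position of the short chords:

\begin{lemma}\label{L:chord}
  Every chord~$P$, with endpoints $x$ and~$y$, satisfies one of the
  following:
  \begin{enumerate}
  \item[(i)] each of $x$ and~$y$ is at distance at most~$|P|$ from a corner,
    along~$\partial D$;
  \item[(ii)] $x$ and~$y$ lie on the same side, at distance at most~$|P|$
    along it;
  \item[(iii)] $x$ and~$y$ lie on the two sides of the same branch, and
    $|P|\ge w/2$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  On~$S$, the graph $\Gamma\cup P$ has two faces, both disks.  They
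  correspond to the two arcs of $\partial D\setminus\{x,y\}$.  Call a
  subpath~$Q$ of a branch \emph{removable} if its interior contains no
  endpoint of~$P$ and has one copy in each of these two arcs.  Deleting the
  interior of a removable path from $\Gamma\cup P$ merges the two faces,
  and so leaves a cut graph.  Hence every removable path has length at
  most~$|P|$.

  Assume first that $x$ and~$y$ are not both copies of interior vertices of
  a single branch.  If $x$ is not a corner, it cuts its side into two
  parts, whose interiors lie in different arcs.  The interior of the other
  side of the same branch contains neither $x$ nor~$y$, so it lies in a
  single arc.  One of the two parts is therefore removable, and it joins
  $x$ to a corner.  The same holds for~$y$, which gives~(i).

  Otherwise, $x$ and~$y$ are copies of interior vertices of one branch.
  Let $Q$ be the subpath of that branch between these two vertices.  If $x$
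  and~$y$ are on the same side, then $Q$ is removable, which gives~(ii).

  The last case is that they are on different sides.  Since $S$ is
  orientable, $\partial D$ runs along the branch once in each direction.
  Thus, if $Q$ is not reduced to a point, we can orient $\partial D$ so
  that one copy of~$Q$ starts at~$x$ and the other starts at~$y$.  These
  copies lie in different arcs, so again $|Q|\le|P|$.  The cycle $P\cup Q$
  is homotopic to a simple closed curve that crosses~$\Gamma$ exactly once.
  If this curve bounded a disk, then the disk would contain a cycle
  of~$\Gamma$, because $\Gamma$ has no vertex of degree one; but no cycle
  of a cut graph separates~$S$.  So $P\cup Q$ is non-contractible, and
  $2|P|\ge|P|+|Q|\ge w$, which gives~(iii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:small}]
  For each branch, choose one vertex on each of its two sides, so that
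  their distance in~$\hat G$ is minimum.  Let $X$ consist of these vertices
  and of the corners; thus $|X|\le24g$.  Join every pair of vertices of~$X$
  by a shortest path in~$\hat G$, breaking ties by a small generic
  perturbation of the edge lengths.  The intersection of any two of these
  paths is then empty or a path.  Let $K$ be their union.  A vertex of~$K$
  outside~$X$ has degree two unless it is an endpoint of such an
  intersection, and there are at most $|X|^4/4$ such endpoints.

  Shrink $D$ radially to a smaller disk~$D'$, and let $K'$ be the image
  of~$K$, with unit edge lengths.  Join each vertex of~$X$ to its image
  in~$K'$ by a radial edge of length zero.  Together with~$\Gamma$, this
  forms a weighted graph~$H_0$ on~$S$.  It is cellular, since its copy
  in~$D$ is connected and contains~$\partial D$.  Expanding $D'$ back
  to~$D$ sends every closed walk of~$H_0$ to a homotopic closed walk of~$G$
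  with the same length, so $\ew(H_0)\ge w$.

  We now suppress the vertices of degree two, other than the endpoints of
  the radial edges, adding up the lengths of the merged edges.  Then we
  lower to~$w$ every edge length that exceeds~$w$.  The result is~$H$.  It
  has at most $2|X|+|X|^4/4\le(24g)^4$ vertices.  Also $\ew(H)\ge w$,
  because a closed walk that uses a shortened edge has length at least~$w$.
  Each branch of~$\Gamma$ is now made of at most three edges, and therefore
  has length at most~$3w$ in~$H$.

  To compare lengths, we view each edge of~$H$ as a segment, scaled
  uniformly if it was shortened, and we allow paths to stop inside an edge.
  This is harmless, since removing the backtracks of a closed curve in~$H$
  turns it into a closed walk that is no longer.

  Let $W$ be a closed walk of~$G$ that is shortest in its homotopy class.
  We can assume that it is non-contractible, so it meets~$\Gamma$.  Cut at
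  its visits to~$\Gamma$, it decomposes into edges of~$\Gamma$ and chords.
  We keep the former, which have length at most one in~$H$.  We replace
  each chord~$P$ according to Lemma~\ref{L:chord}:
  \begin{itemize}
  \item In case~(i), we follow $\partial D$ from~$x$ to the nearest corner,
    go through~$K'$ to the corner nearest to~$y$, and follow $\partial D$
    to~$y$.  The two corners are at distance at most $3|P|$ in~$\hat G$, so
    the total length is at most~$5|P|$.
  \item In case~(ii), we follow the side from $x$ to~$y$, with length at
    most~$|P|$.
  \item In case~(iii), we follow the side of~$x$ to its chosen vertex, go
    through~$K'$ to the chosen vertex of the other side, and follow that
    side to~$y$.  The length is at most $3w+|P|+3w\le13|P|$.
  \end{itemize}
  Each replacement takes place in the disk~$D$ and keeps the endpoints, so
  the homotopy class of~$W$ is preserved.
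\end{proof}

\subsection{Contracting Random Balls}

\begin{proof}[Proof of Proposition~\ref{P:carve}]
  We partition the vertices of~$H$ into random \emph{clusters}, show that
  every short path can be rerouted so as to change clusters only
  $O(\log n)$ times, and contract the clusters.  We set
  \[\mu=\frac{w}{24\log n},\qquad M=\lceil124\log n\rceil\le126\log n.\]

  \paragraph*{Building the clusters:}
  Order the vertices arbitrarily.  While some vertex is not in a cluster,
  let $z$ be the first such vertex, and draw a new independent radius~$\rho$
  from the exponential distribution with mean~$\mu$.  The next cluster is
  the set of vertices at distance at most~$\rho$ from~$z$ in the subgraph
  induced by the remaining vertices.  In each cluster we keep a shortest
  path tree rooted at its center; let $F$ be the union of these trees.
  There are at most $n$ clusters, so with probability at least
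  $1-ne^{-w/(8\mu)}=1-n^{-2}$, all radii are less than~$w/8$.

  \paragraph*{Following one path:}
  For each pair of vertices at distance at most~$w/4$, fix in advance a
  simple shortest path between them, called a \emph{test path}.  Let $P$ be
  a test path.  Group its vertices into \emph{blocks} according to the
  integer part of $10d/\mu$, where $d$ is the distance from the start
  of~$P$.  Each block is a subpath of length at most $\mu/10$, and the
  number of blocks is at most $60\log n+1\le M/2$.

  At the beginning, all vertices of~$P$ are \emph{active}.  A new cluster
  is \emph{effective} if it contains an active vertex.  In this case, we
  consider the subpath of~$P$ from the first to the last active vertex that
  it contains, call it a \emph{detour}, and make all its vertices inactive.
  Thus, at any time, no active vertex belongs to a cluster.

  A \emph{run} is a maximal sequence of consecutive active vertices within
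  a block.  An effective cluster increases the number of runs by at most
  one.  If it contains an entire run, then it decreases this number by at
  least one; otherwise, we say that it \emph{fails}.

  Condition on everything that happened before the radius~$\rho$ of a
  cluster with center~$z$ is drawn.  Let $v$ be an active vertex closest
  to~$z$ in the remaining graph, at distance~$d$.  The cluster is effective
  exactly when $\rho\ge d$.  The run of~$v$ is a path in the remaining
  graph, so the cluster contains it if $\rho\ge d+\mu/10$.  The exponential
  distribution has no memory.  Hence, given that the cluster is effective,
  it fails with probability at most $1-e^{-1/10}\le1/10$.

  Let $f$ be the number of failures among the first $M$ effective clusters,
  or among all of them if there are fewer.  By the previous paragraph, the
  expectation of~$3^f$ is at most $(6/5)^M$.  If there are at least $M$
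  effective clusters, then, since the number of runs stays non-negative, we
  have $M/2+f-(M-f)\ge0$, that is, $f\ge M/4$.  By Markov's inequality,
  this has probability at most
  \[(6/5)^M\,3^{-M/4}\le e^{-0.09M}\le n^{-11}.\]
  There are at most $n^2$ test paths, and $n^{-2}+n^{-9}<1$.  So we can fix
  an outcome in which all radii are less than $w/8$ and each test path has
  fewer than $M$ detours.

  \paragraph*{Rerouting:}
  The detours of a test path~$P$ cover its vertices, because every vertex
  eventually joins a cluster.  Any two of them are nested or disjoint,
  because the endpoints of a detour are active when it is created.  Thus
  the maximal detours partition the vertices of~$P$.  Replace each maximal
  detour with the path of~$F$ that has the same endpoints.  Both paths have
  length at most $w/4$, and $\ew(H)\ge w$, so they are homotopic.  It
  follows that $P$ is homotopic, with fixed endpoints, to a walk with fewer
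  than $M$ edges outside~$F$.  The same is then true of every walk of
  length at most~$w/4$, since such a walk is homotopic to the test path
  between its endpoints.

  Now let $W$ be a non-contractible closed walk, so that $|W|\ge w$.  Cut
  it greedily into subwalks, ending each one as soon as its length
  exceeds~$w/4$.  Each subwalk consists of a walk of length at most~$w/4$
  followed by at most one edge, and there are at most $4|W|/w+1\le5|W|/w$
  subwalks.  So $W$ is homotopic to a closed walk in which at most
  $5M|W|/w\le630|W|\log n/w$ edges are outside~$F$.  To obtain~$Y$, we
  extend $F$ to a spanning tree of~$H$, contract this tree on the surface,
  and give length one to the remaining edges.
\end{proof}

\section{Colorings}\label{S:color}

\subsection{Coloring-Flow Duality and Graphs with Even Faces}

\begin{theorem}\label{T:duality}
  Every cellular graph~$G$ on~$S$ satisfies
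  \[\frac1{\chil(G)}-\frac1{\chi_c(G)}\le\frac{C\log g}{\ew(G)}.\]
\end{theorem}

Before proving this, we derive the logarithmic form of Hutchinson's theorem.

\begin{corollary}\label{C:even}
  Let $G$ be a cellular graph on~$S$ whose faces all have even length.  If
  $\ew(G)\ge6C\log g$, then $G$ is 3-colorable.  More generally, if
  $\ew(G)\ge(4k+2)C\log g$, then $G$ has a homomorphism to the cycle of
  length $2k+1$.
\end{corollary}
\begin{proof}
  The dual graph has even degrees.  An Eulerian orientation of it gives a
  cocycle on~$G$ with values~$\pm1$, so $\chil(G)=2$.  By
  Theorem~\ref{T:duality},
  $1/\chi_c(G)\ge\frac12-\frac1{4k+2}=\frac k{2k+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:duality}]
  Let $q=\chil(G)$ and $\varepsilon=C\log g/\ew(G)$.  We can assume that
  $q\varepsilon<1$.  Let $\varphi$ be a real cocycle on~$G$ with
  $1\le|\varphi(e)|\le q-1$ for all~$e$, and let $Y$ be given by
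  Theorem~\ref{T:coarse}.

  Each edge of~$Y$ is a closed curve.  Assigning to it the corresponding
  period of~$\varphi$ defines a cocycle on~$Y$.  We reduce this cocycle
  modulo~$q$ and lift it again using Lemma~\ref{L:lift}.  The periods of
  the lift form a homomorphism $\theta\colon\pi_1(S)\to\R$ that agrees
  modulo~$q$ with the periods of~$\varphi$, and
  \[|\theta(\gamma)|\le q\|\gamma\|_Y\le q\varepsilon\|\gamma\|_G.\]

  Let $\eta_0$ be any cocycle on~$G$ with periods~$\theta$, and give each
  directed edge~$e$ the cost $q\varepsilon-\eta_0(e)$.  By the inequality
  above, no closed walk has negative cost.  The minimum cost $p(v)$ of a
  walk from a fixed vertex to~$v$ is thus well defined.  The cocycle
  $\eta(uv)=\eta_0(uv)+p(v)-p(u)$ has periods~$\theta$, and is at most
  $q\varepsilon$ on both orientations of each edge.  So
  $|\eta|\le q\varepsilon$.

  All periods of $\varphi-\eta$ are multiples of~$q$.  Summing this cocycle
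  along paths therefore maps the vertices of~$G$ to $\R/q\Z$, with adjacent
  vertices at distance at least $1-q\varepsilon$.  After rescaling, we get
  $\chi_c(G)\le q/(1-q\varepsilon)$, which is the desired inequality.
\end{proof}

\subsection{Eulerian Triangulations}

\begin{theorem}\label{T:eulerian}
  Every Eulerian triangulation of~$S$ with edge-width at least $65C\log g$
  is 4-colorable.
\end{theorem}

An Eulerian triangulation can be 3-colored locally, but the colors may be
permuted when one goes around a non-contractible curve.  As in~\cite{HRS},
the fourth color serves to exchange two colors gradually.  The two lemmas
below show that there is enough room for all these exchanges.

We identify the three colors with $\Z/3\Z$.  Every permutation of them has
the form $x\mapsto\pm x+t$.  Let $F_2$ be the free group on two letters $a$
and~$b$, and let $u\mapsto\bar u$ be the homomorphism from~$F_2$ to the
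symmetric group~$\mathfrak S_3$ given by the transpositions
$\bar a\colon x\mapsto-x$ and $\bar b\colon x\mapsto1-x$.

\begin{lemma}\label{L:free}
  Let $Y$ be a cellular graph on~$S$ with a single vertex.  Every
  homomorphism $\rho\colon\pi_1(S)\to\mathfrak S_3$ lifts to a homomorphism
  $\psi\colon\pi_1(S)\to F_2$ that maps each edge of~$Y$ to a word of
  length at most~$13$.
\end{lemma}

Let $B$ be the graph with one vertex and two loops of length one, whose
fundamental group is~$F_2$.  The second lemma is a known fact on maps
between graphs, usually credited to White; see Francaviglia and
Martino~\cite{FrM}.  We include its short proof.

\begin{lemma}\label{L:white}
  Let $G$ be a finite connected graph, let $f_0\colon G\to B$ be
  continuous, and let $\lambda>0$.  Assume that the image of every closed
  walk~$W$ is homotopic to a closed walk of length at most $\lambda|W|$.
  Then $f_0$ is homotopic to a $\lambda$-Lipschitz map.
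\end{lemma}

\begin{proof}[Proof of Theorem~\ref{T:eulerian}]
  Let $G$ be the triangulation, and let $\tilde G$ be its lift to the
  universal cover of~$S$.  A 3-coloring of one triangle propagates to the
  adjacent triangles, and it does so consistently around each vertex since
  the degrees are even.  So $\tilde G$ has a 3-coloring~$\kappa$, which is
  unique up to a permutation of the colors.  Hence there is a homomorphism
  $\rho\colon\pi_1(S)\to\mathfrak S_3$ with
  $\kappa(\gamma v)=\rho(\gamma)(\kappa(v))$.

  Take $Y$ from Theorem~\ref{T:coarse} and $\psi$ from Lemma~\ref{L:free}.
  Then $\psi(\gamma)$ is conjugate to a word of length at most
  $13\|\gamma\|_Y\le\|\gamma\|_G/5$.  By Lemma~\ref{L:white}, the
  homomorphism $\pi_1(G)\to\pi_1(S)\to F_2$ is induced, up to conjugation,
  by a $\frac15$-Lipschitz map from $G$ to~$B$.  A suitable lift of it is a
  $\frac15$-Lipschitz map~$f$ from~$\tilde G$ to the Cayley tree~$T$
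  of~$F_2$, with $f(\gamma v)=\psi(\gamma)f(v)$.

  We attach to each point $p$ of~$T$ an injection
  $\iota_p\colon\Z/3\Z\to\Z/3\Z\cup\{\infty\}$.  Consider the edge from the
  identity to a generator, and let $i$ and~$j$ be the two colors exchanged
  by this generator.  Parameterize the edge by $[0,1]$.  The injection
  $\iota_p$ always fixes the third color, and it maps the pair $(i,j)$ to
  \[(i,j),\qquad(\infty,j),\qquad(\infty,i),\qquad(j,i)\]
  on $[0,\frac14)$, $[\frac14,\frac12)$, $[\frac12,\frac34]$, and
  $(\frac34,1]$, respectively.  We extend this to~$T$ by the rule
  $\iota_{up}=\iota_p\circ\bar u^{-1}$ for $u\in F_2$, which is consistent
  at the vertices.  If $p$ and~$p'$ are at distance less than~$\frac14$,
  then $\iota_p$ and~$\iota_{p'}$ differ on at most one element.  As they
  are injective, this implies $\iota_p(x)\ne\iota_{p'}(x')$ whenever
  $x\ne x'$.

  Give each vertex~$v$ of~$\tilde G$ the color $\iota_{f(v)}(\kappa(v))$.
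  By the previous paragraph, adjacent vertices receive different colors.
  Since $\overline{\psi(\gamma)}=\rho(\gamma)$, the vertices $v$
  and~$\gamma v$ receive the same color.  So we have 4-colored~$G$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:free}]
  We first lift $\rho$ to the group~$D_\infty$ of the maps
  $x\mapsto\pm x+t$ on~$\Z$.  For each directed edge~$e$ of~$Y$, write
  $\rho(e)$ as $x\mapsto s(e)x+t(e)$.  The signs $s(e)$ define a double
  cover of~$S$, which is orientable but possibly disconnected.  The lift
  of~$Y$ has two vertices $+1$ and~$-1$, and an edge $(e,\epsilon)$ from
  $\epsilon$ to $\epsilon s(e)$ for each $e$ and each sign~$\epsilon$.
  Assign to $(e,\epsilon)$ the value $\epsilon\,t(e)$.  The sum of these
  values along the lift of a walk $e_1\cdots e_m$ that starts at~$\epsilon$
  is $\epsilon$ times the translation part of
  $\rho(e_1)\circ\dots\circ\rho(e_m)$.  In particular, they form a cocycle
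  modulo~$3$.

  By Lemma~\ref{L:lift}, this cocycle lifts to an integer cocycle~$z$ with
  $|z|\le3$.  Let $t'(e)=z(e,-1)-z(e,+1)$.  Then $|t'(e)|\le6$, and
  $t'(e)\equiv-2t(e)\equiv t(e)\pmod3$.  Moreover, the values
  $\epsilon\,t'(e)=z(e,-\epsilon)-z(e,\epsilon)$ form a cocycle, being a
  difference of two cocycles.  By the same computation as above, the maps
  $x\mapsto s(e)x+t'(e)$ compose to the identity around each face of~$Y$.
  They thus define a lift of~$\rho$ to~$D_\infty$.

  The group $D_\infty$ has the presentation $\langle a,b\mid a^2,b^2\rangle$,
  where $a$ is $x\mapsto-x$ and $b$ is $x\mapsto1-x$.  The element
  associated with~$e$ is a word of length at most $2|t'(e)|+1\le13$.  Mark
  one point on~$e$ for each letter of this word, in order.  The word read
  around a face is trivial in~$D_\infty$, so it can be erased by repeatedly
  cancelling two equal adjacent letters.  Following these cancellations, we
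  pair the marked points by disjoint arcs inside the face.  Altogether, the
  arcs form disjoint simple closed curves, each labeled $a$ or~$b$.  They
  are two-sided because $S$ is orientable, so we can choose a positive
  crossing direction for each of them.  For a loop~$\gamma$, let
  $\psi(\gamma)$ be the sequence of labels of the curves it crosses, with
  exponents $\pm1$ given by the crossing directions.  This is a
  homomorphism to~$F_2$ with the required properties.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:white}]
  By the Arzel\`a--Ascoli theorem, the maps homotopic to~$f_0$ have a
  smallest Lipschitz constant~$\lambda'$.  Assume that $\lambda'>\lambda$.
  Consider the optimal maps that run through each edge at constant speed
  and without backtracking, and call an edge \emph{fast} if this speed
  is~$\lambda'$.  Choose such a map~$f$ with as few fast edges as possible;
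  there is at least one.

  Let $v$ be an endpoint of a fast edge.  If the images of all fast edges
  at~$v$ left $f(v)$ in the same direction, we could move $f(v)$ slightly
  in that direction.  This would slow down these edges without creating new
  fast ones, which is impossible.  So, after arriving at~$v$ along a fast
  edge, we can always leave along a fast edge in such a way that the image
  does not backtrack.  Eventually a directed edge is repeated, and we get a
  closed walk~$W$ whose image has length $\lambda'|W|$ and never
  backtracks.  This image is shortest in its homotopy class, a
  contradiction.
\end{proof}

\subsection{Lower Bounds}

The three results above are optimal up to the constants.  The examples come,
as usual, from graphs with large girth and large chromatic number.

\begin{proposition}\label{P:lower}
  There is a constant $c>0$ such that, for every large enough~$g$ and every
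  $k\ge1$, the surface~$S$ has:
  \begin{enumerate}
  \item a quadrangulation~$G$ with $\ew(G)\ge ck\log g$ and
    $\frac12-\frac1{\chi_c(G)}>\frac1{4k+2}$, which thus has no
    homomorphism to the cycle of length $2k+1$;
  \item an Eulerian triangulation with edge-width at least $c\log g$ that
    is not 4-colorable.
  \end{enumerate}
\end{proposition}
\begin{proof}
  By a theorem of Erd\H{o}s~\cite{Er}, there is a connected simple
  graph~$G_0$ with at most $\sqrt g$ vertices, girth $\Omega(\log g)$, and
  chromatic number at least five.  Let $j$ be the largest odd integer with
  $3j\le2k+1$.  Subdivide each edge of~$G_0$ into $j$ edges.  The girth~$w$
  of the resulting graph is $\Omega(k\log g)$.

  Embed this graph cellularly on some orientable surface.  It has an even
  number of faces of odd length.  Pair them, and connect the two faces of
  each pair by a handle carrying a new path of length~$w$.  All faces now
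  have even length, and by Euler's formula the genus is at most~$g$.  To
  raise the genus by one while keeping even faces, we attach at a vertex
  two new cycles of length~$w$ whose ends alternate around it.  In this way
  we obtain a cellular graph~$G_1$ on~$S$, with even faces and girth at
  least~$w$.

  Inside each face of~$G_1$, add $w$ concentric rings of quadrangles, with
  one quadrangle per ring for each edge of the facial walk.  Fill the
  central disk with a new vertex adjacent to every second vertex of its
  boundary.  Let $G$ be the resulting quadrangulation.  A closed walk of
  length less than~$w$ either stays inside a face of~$G_1$, or avoids the
  central disks and can be pushed radially to a closed walk of~$G_1$ that
  is no longer.  In both cases it is contractible, so $\ew(G)\ge w$.

  Let $\delta=\frac12-\frac1{\chi_c(G)}$.  We can map the vertices of~$G$
  to $\R/\Z$ so that the difference along each edge is within $\delta$
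  of~$\frac12$.  Since $j$ is odd, the difference along each edge of~$G_0$
  is within $j\delta$ of~$\frac12$.  As $G_0$ is not 3-colorable,
  $j\delta>\frac16$, so $\delta>\frac1{4k+2}$.  This proves~(1).

  For~(2), take $k=1$, so that $G$ contains~$G_0$, and add in each
  quadrangle a vertex adjacent to its four corners.  The new vertices have
  degree four, the old degrees are doubled, and the edge-width is
  unchanged.
\end{proof}

\section{Splitting Cycles of Prescribed Type}\label{S:split}

Recall that a splitting cycle of type~$h$, where $1\le h\le g/2$, is a cycle
without repeated vertices that separates $S$ into parts of genus $h$ and
$g-h$.  We prove two complementary statements.

\begin{theorem}\label{T:split}
  Every cellular graph on~$S$ with face-width at least $4C\log g$ has
  splitting cycles of all types.
\end{theorem}

\begin{theorem}\label{T:nosplit}
  There is a constant $c>0$ such that, for infinitely many~$g$ and for
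  every $w$ with $4\le w\le c\log g$, some triangulation of genus~$g$ and
  face-width at least~$w$ has no splitting cycle of type larger than
  $c^{-1}g^{1-c/w}$.
\end{theorem}

For $w=\delta\log g$, the last bound is $c^{-1}e^{-c/\delta}g$.  This is an
arbitrarily small fraction of~$g$ if $\delta$ is a small constant, so the
logarithm in Theorem~\ref{T:split} cannot be improved.

\subsection{Proof of Theorem~\ref{T:split}}

We first find a curve of the right type that is simple from the point of
view of~$Y$.

\begin{lemma}\label{L:curve}
  Let $Y$ be a cellular graph on~$S$ with a single vertex, and let
  $1\le h<g$.  Some simple closed curve separates $S$ into parts of genus
  $h$ and $g-h$, avoids the vertex of~$Y$, and crosses each edge of~$Y$ at
  most twice.
\end{lemma}
\begin{proof}
  The dual graph~$Y^*$ has a single face, so its regular neighborhood has
  genus~$g$ and one boundary component.  Consider any connected subgraph
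  of~$Y^*$ whose neighborhood has one boundary component and positive
  genus.  It contains a cycle.  Deleting an edge of this cycle keeps it
  connected and, by orientability, splits the boundary into two components.
  By connectivity, some remaining edge has one component on each side.
  Deleting this edge also keeps the subgraph connected, and merges the two
  components.  By Euler's formula, the genus has dropped by one.

  We repeat this until the genus is~$h$.  The boundary of the neighborhood
  then runs twice along each remaining edge of~$Y^*$, so it crosses each
  edge of~$Y$ at most twice.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:split}]
  Let $G$ be the graph and $R$ its radial graph.  Apply
  Theorem~\ref{T:coarse} to~$R$ to obtain~$Y$, and let $\sigma$ be the curve
  of Lemma~\ref{L:curve} for the desired type.  By~\eqref{E:radial}, every
  closed curve~$\gamma$ satisfies
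  \[i(\sigma,\gamma)\le2\|\gamma\|_Y
    \le\frac{2C\log g}{2\fw(G)}\,\|\gamma\|_R
    \le\frac12\crs(G,\gamma).\]
  So the first condition of Theorem~\ref{T:schrijver} holds, with a strict
  inequality unless $\gamma$ avoids~$G$.  If $\gamma$ avoids~$G$ and is the
  concatenation of $\gamma_1$ and~$\gamma_2$, then
  $\crs(G,\gamma_j)=i(\sigma,\gamma_j)=0$, so the second condition does not
  concern it.  Hence $G$ has a cycle homotopic to~$\sigma$.  Homotopic
  non-contractible simple closed curves are isotopic, so this cycle is
  splitting and has the desired type.
\end{proof}

\subsection{Proof of Theorem~\ref{T:nosplit}}\label{S:split-lower}

The idea is that a coarse net of a hyperbolic surface has exponentially few
points, while its Delaunay edges are only linearly long.  A cycle cannot
repeat a vertex, so it is too short to cut the surface evenly.

\begin{lemma}\label{L:net}
  Let $X$ be a hyperbolic surface of genus~$g$ and systole at least~$s$,
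  and let $0<r\le s/8$.  Then $X$ has a triangulation with at most
  $2g/(\cosh(r/2)-1)$ vertices, whose edges are geodesics of length at
  most~$2r$.  Its edge-width is at least $s/(2r)$.
\end{lemma}
\begin{proof}
  Take a maximal set of points at pairwise distance at least~$r$.  The open
  disks of radius $r/2$ around them are embedded and disjoint, and each has
  area $2\pi(\cosh(r/2)-1)$, while $X$ has area less than $4\pi g$.  This
  bounds the number of points.  By maximality, every point of~$X$ is within
  distance~$r$ of the set.  The Delaunay cells of its lift to the
  hyperbolic plane are therefore convex polygons inscribed in circles of
  radius at most~$r$.  We project them to~$X$ and triangulate them by
  diagonals.  All edges have length at most~$2r$, so a non-contractible
  closed walk has at least $s/(2r)\ge4$ edges.  Geodesics form no
  contractible loop or bigon, so the graph is simple.
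\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:nosplit}]
  Let $X$ be a surface from Theorem~\ref{T:arith}, and assume that
  $4\le w\le\frac12c_1\log g$.  We apply Lemma~\ref{L:net} with
  $s=c_1\log g$ and $r=s/(2w)\ge1$, obtaining a triangulation of face-width
  at least~$w$.  Any cycle in it has hyperbolic length at most
  \[\frac{4rg}{\cosh(r/2)-1}=O(ge^{-r/3}).\]
  Consider a splitting cycle of type~$h$.  The simple closed geodesic
  isotopic to it is no longer, and by the Gauss--Bonnet formula, the
  smaller of the two parts that it bounds has area $2\pi(2h-1)$.  The bound
  on the Cheeger constant gives $2\pi c_2(2h-1)=O(ge^{-r/3})$, that is,
  $h=O(g^{1-c_1/(6w)})$.  The theorem follows for $c$ small enough.
\end{proof}

\paragraph*{Remark on planarizing cycles.}
The same triangulations show that the classical method, which cuts the
surface along $g$ disjoint non-contractible cycles, cannot reach a
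logarithmic bound.  In Lemma~\ref{L:net}, such cycles would use at least
$gs/(2r)$ vertices, and there are at most $16g/r^2$.  So they do not exist
for $r=33/s$, although the edge-width is then $\Omega(\log^2g)$.

\medskip

Dvo\v{r}\'ak, Kr\'al', and Thomas~\cite{DKT} extended Hutchinson's theorem
to all triangle-free graphs.  Our proof does not cover this case, because a
face of odd length prevents the existence of a cocycle with values~$\pm1$.
We leave it open:

\begin{question}
  Does edge-width $O(\log g)$ suffice for every triangle-free graph on an
  orientable surface of genus~$g$ to be 3-colorable?
\end{question}

\end{document}
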